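\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\opL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\chr}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lsa}{\preccurlyeq}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Real}{Re}

\begin{document}

\title[Riesz means and nonnegative curvature]{The critical index of Riesz means on manifolds of nonnegative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a complete $n$-manifold with nonnegative Ricci curvature, Riesz means of order $\delta>n|1/p-1/2|$ are known to be uniformly bounded on $L^p$. For $p=1$ this asks for half a derivative more than in Euclidean space. We show that, for every $n\geq3$ and $p\neq2$, the index $n|1/p-1/2|$ cannot be lowered, even if the sectional curvature is positive and no geodesic is trapped. We also find the sharp Sobolev exponents for spectral multipliers in this class, and prove that H\"ormander's sup-norm bound for eigenfunctions has no version that is uniform over positively curved closed manifolds. The proofs rest on a tunnelling effect on convex hypersurfaces.
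\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the results}

Let $M$ be a complete Riemannian manifold of dimension $n$, and let $\opL=-\Delta$ be its nonnegative Laplace--Beltrami operator. The Riesz means of order $\delta\geq0$ are the operators
\[
S_R^\delta=(1-\opL/R^2)_+^\delta,\qquad R>0.
\]
For $p\in[1,\infty]$, let $\delta_M(p)$ be the infimum of the $\delta$ such that $\sup_{R}\|S_R^\delta\|_{p\to p}<\infty$. For $q\in[1,\infty]$, let $s_M(p,q)$ be the infimum of the $s\geq0$ such that
\begin{equation}\label{eq:mult}
\sup_{t>0}\|m(t\opL)\|_{p\to p}\lesssim\|m\|_{L^q_s}\qquad\text{for all } m\in C_c^\infty([1/2,2]),
\end{equation}
where $L^q_s$ is the $L^q$ Sobolev space of order $s$ on $\RR$.

In Euclidean space $\delta_M(1)=(n-1)/2$ and $s_M(1,2)=n/2$. The same values are obtained on any fixed closed manifold, by results of Sogge \cite{So} and Seeger and Sogge \cite{SS} based on H\"ormander's estimates for the spectral function \cite{Ho}; see \cite{Zh} for other values of $p$. They are also obtained on nontrapping asymptotically conic manifolds, as shown by Guillarmou, Hassell and Sikora \cite{GHS}.

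Less is available if one only assumes that $\Ric\geq0$. Set
\[
\sigma_p=n\,|1/p-1/2|.
\]
The Bishop--Gromov inequality and the heat kernel bounds of Li and Yau \cite{LY} imply that
\begin{equation}\label{eq:upper}
\sup_{t>0}\|m(t\opL)\|_{p\to p}\lesssim\|m\|_{L^\infty_s}\qquad\text{whenever } s>\sigma_p \text{ and } \operatorname{supp}m\subseteq[-1,1];
\end{equation}
see \cite{He,DOS}, and \cite[Theorem A and Proposition 2.3]{COSY} for this form. Hence
\begin{equation}\label{eq:upper2}
\delta_M(p)\leq\sigma_p,\qquad s_M(p,q)\leq\sigma_p+1/q.
\end{equation}
The first inequality goes back to Alexopoulos and Lohou\'e \cite{AL}. In particular $\delta_M(1)\leq n/2$ and $s_M(1,2)\leq(n+1)/2$, and both bounds exceed the Euclidean values by $1/2$.

Is this half derivative really lost under a curvature hypothesis? To our knowledge the question has been open since \cite{AL}. The closest result in the negative direction is in \cite{GHS}: on certain asymptotically Euclidean manifolds with trapping, the restriction estimate, which is the usual route to the Euclidean exponents, fails at high energy. Those examples cannot have $\Ric\geq0$, since an asymptotically Euclidean manifold with $\Ric\geq0$ is flat. Moreover, a convex hypersurface which is the graph of a function with positive Hessian has no trapped geodesics at all.

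Our main result answers the question in all dimensions $n\geq3$. Let $X_n$ be the space of smooth convex functions on $\RR^n$, with the topology of $C^\infty(\RR^n)$. It is completely metrisable.

\begin{thm}\label{thm:main}
Let $n\geq3$. For all $F$ in a residual subset of $X_n$, the graph $M\subseteq\RR^{n+1}$ of $F$ is a complete manifold with positive sectional curvature and no trapped geodesics, and the following hold.
\begin{enumerate}[label=(\roman*)]
\item\label{en:exact} For all $p,q\in[1,\infty]$ with $p\neq2$,
\[
\delta_M(p)=\sigma_p,\qquad s_M(p,q)=\sigma_p+1/q.
\]
\item\label{en:weak} If \eqref{eq:mult} holds with the $L^1\to L^{1,\infty}$ norm on the left-hand side, then $s\geq n/2+1/q$.
\end{enumerate}
\end{thm}

So both inequalities in \eqref{eq:upper2} are sharp. Part \ref{en:weak} shows that the Mihlin--H\"ormander theorem of \cite{He,DOS}, which requires an $L^\infty$ Sobolev condition of order $s>n/2$, cannot be strengthened to an $L^q$ condition with the same threshold for any finite $q$.

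The proof of Theorem \ref{thm:main} exploits low frequencies. If only the Ricci curvature is required to be nonnegative, then the same loss occurs as $R\to\infty$, for metrics uniformly close to the Euclidean metric $g_{\mathrm E}$.

\begin{thm}\label{thm:ricci}
Let $n\geq3$ and $A>1$. There is a smooth metric $g$ on $\RR^n$, with $\Ric_g\geq0$ and $A^{-1}g_{\mathrm E}\leq g\leq Ag_{\mathrm E}$, which is conical outside a compact set, satisfies \ref{en:exact} and \ref{en:weak}, and is such that
\[
\limsup_{R\to\infty}\|S_R^\delta\|_{p\to p}=\infty\qquad\text{whenever } 0\leq\delta<\sigma_p.
\]
\end{thm}

By the uniform boundedness principle, Riesz means of these orders fail to converge in $L^p$.

There is a parallel question for eigenfunctions. Let $M$ be closed and $\opL u=\lambda u$, with $\lambda>0$. If $\Ric\geq0$, then the bounds of \cite{LY} give
\begin{equation}\label{eq:sup}
\Vol(M)\,\|u\|_\infty^2\leq C\,\bigl(\sqrt\lambda\,\diam M\bigr)^{\beta}\,\|u\|_2^2
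\end{equation}
with $\beta=n$ and $C=C(n)$. By \cite{Ho}, one can take $\beta=n-1$ if $C$ is allowed to depend on the metric.

\begin{thm}\label{thm:eigen}
Let $n\geq3$ and $0\leq\beta<n$. There is no constant $C$ such that \eqref{eq:sup} holds for all nonconstant eigenfunctions on all smooth closed convex hypersurfaces of $\RR^{n+1}$ with positive sectional curvature.
\end{thm}

We do not treat the case $n=2$, nor the behaviour at the critical orders themselves.

\subsection{Proof strategy}
A multiplier adapted to a spectral window of width $\eps$ has a kernel that lives at distances up to $1/\eps$. To saturate \eqref{eq:upper}, we need a function concentrated near a point that has substantial mass in such a window, and whose spectral projection spreads over the whole ball of radius $1/\eps$. A very long-lived resonance does both. The link between quasimodes and large resolvents is classical (see the examples in \cite{GHS,RT}). What we need is a lower bound for $L^p$ norms that is uniform over a degenerating family of manifolds with conical ends.

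The main geometric problem is to produce such resonances in positive curvature. The horizontal sections of a convex graph increase with the height, so one might expect their eigenvalues to decrease, which would push waves outwards. This need not happen. The lowest odd eigenvalue of the boundary of a thin tube is smaller than that of the boundary of a double cone containing it. If the sections pass from the first shape to the second and then grow slowly, odd waves meet a long potential barrier. This is a variant of the well-known failure of domain monotonicity for Neumann eigenvalues of convex sets (see \cite{Fu}). Using a symmetry to create a spectral threshold is a standard device for waveguides \cite{ELV}, and the Baire category argument is in the spirit of \cite{Si}. Positively curved manifolds with embedded eigenvalues were recently constructed in \cite{Emb}; we do not use that construction.

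For Theorem \ref{thm:ricci} the trap is classical. We create a stable closed geodesic by a conformal change that is small in $C^0$ and does not destroy the sign of the Ricci curvature.

\subsection{Structure of the paper}
Section \ref{s:reduction} reduces Theorems \ref{thm:main} and \ref{thm:ricci} to lower bounds for narrow multipliers, which Section \ref{s:cone} derives from spectral concentration. Section \ref{s:tunnel} shows that a potential barrier produces such concentration. Theorem \ref{thm:ricci} is proved in Section \ref{s:ricci}, and Theorems \ref{thm:main} and \ref{thm:eigen} in Section \ref{s:convex}.

\subsection{Notation}
The spectral measure of $\opL$ is denoted by $P$. Norms without subscripts are $L^2$ norms or $L^2\to L^2$ norms. We identify the characteristic function $\chr_Z$ with the corresponding multiplication operator. We fix $\varphi\in C_c^\infty([-1,1])$ with $0\leq\varphi\leq1$ and $\varphi=1$ on $[-1/2,1/2]$, and set $\varphi_{\lambda,\eps}(s)=\varphi((s-\lambda)/\eps)$.

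Some auxiliary metrics are only measurable, and locally bounded above and below. For these, $\opL$ is the operator associated with the form $\|\nabla u\|^2$.

\section{Reduction to narrow multipliers}\label{s:reduction}

For $p\in[1,2)$ and $\sigma\geq0$, define
\[
\cN_{p,\sigma}(M)=\sup_{\lambda>0,\ 0<\eps\leq\lambda/8}(\eps/\lambda)^\sigma\,\|\varphi_{\lambda,\eps}(\opL)\|_{p\to p}.
\]
This quantity does not change if the metric is multiplied by a constant.

\begin{prp}\label{prp:reduction}
Let $M$ be complete, with $\Ric\geq0$.
\begin{enumerate}[label=(\alph*)]
\item\label{en:BR} If $\sup_{R\geq R_0}\|S_R^\delta\|_{p\to p}<\infty$ for some $R_0\geq 0$, then $\|\varphi_{\lambda,\eps}(\opL)\|_{p\to p}\lesssim(\lambda/\eps)^\delta$ for all $\lambda>2R_0^2$ and $0<\eps\leq\lambda/8$.
\item\label{en:red} If $\cN_{p,\sigma}(M)=\infty$ for all $p\in[1,2)$ and $\sigma\in[0,\sigma_p)$, then $M$ satisfies \ref{en:exact} and \ref{en:weak} of Theorem \ref{thm:main}.
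\end{enumerate}
\end{prp}

\begin{proof}
Fix an integer $k>\delta+1$. By Taylor's formula, for a suitable constant $c$,
\[
\varphi(s)=\int_\RR(t-s)_+^\delta\,w(t)\,dt,\qquad w(t)=c\int_t^\infty(v-t)^{k-\delta-2}\varphi^{(k)}(v)\,dv.
\]
The function $w$ is bounded and vanishes for $t>1$. Integration by parts shows that it is $O(|t|^{-\delta-2})$ at $-\infty$, so $w\in L^1$. Choose $\psi\in C_c^\infty((3/4,2))$ equal to $1$ on $[7/8,9/8]$. Rescaling, we get
\[
\varphi_{\lambda,\eps}(\opL)=\psi(\opL/\lambda)\int_{3\lambda/4}^{9\lambda/8}S_{\sqrt t}^\delta\,\Bigl(\frac t\eps\Bigr)^{\delta}\,w\Bigl(\frac{t-\lambda}{\eps}\Bigr)\,\frac{dt}{\eps}.
\]
The operators $\psi(\opL/\lambda)$ are uniformly bounded on $L^p$ by \eqref{eq:upper}, and \ref{en:BR} follows.

For \ref{en:red}, we may assume by duality that $p<2$. Part \ref{en:BR} gives $\delta_M(p)\geq\sigma_p$. Since $\|\varphi_{1,\eps}\|_{L^q_s}\lesssim\eps^{1/q-s}$, we also have $s_M(p,q)\geq\sigma_p+1/q$. Together with \eqref{eq:upper2}, this is \ref{en:exact}. Finally, interpolating the weak type bound in \ref{en:weak} with $\|\varphi_{\lambda,\eps}(\opL)\|\leq1$ shows that $\cN_{p,\sigma}(M)<\infty$ for $p\in(1,2)$ and $\sigma=(2/p-1)(s-1/q)_+$. This forces $s-1/q\geq n/2$.
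\end{proof}

\section{Manifolds with a conical end}\label{s:cone}

\subsection{Summary of the results}
In this section $M$ is a smooth, connected, complete manifold of dimension $n\geq3$. We assume that the complement of a compact subset of $M$ is the cone
\[
(1,\infty)\times Y,\qquad g=dr^2+r^2g_Y,
\]
where $Y$ is the round $(n-1)$-sphere of radius $\kappa\in(0,1]$. We set $Z=M\setminus\{r\geq4\}$.

\begin{prp}\label{prp:cone}
Let $p\in[1,2)$ and $\sigma\in[0,\sigma_p)$. There is $N=N(n,p,\sigma)$ with the following property. Suppose that
\[
\Lambda\geq\max\{2,\kappa^{-1},\Vol(Z)\},\qquad \lambda_0\in[\Lambda^{-1},\Lambda],\qquad 0<\eps_0\leq\Lambda^{-N},
\]
and that
\begin{equation}\label{eq:conc}
\|P([\lambda_0-\eps_0,\lambda_0+\eps_0])\,\chr_Z\|^2>1/2.
\end{equation}
Then there are $\lambda\in[\lambda_0/2,2\lambda_0]$ and $\eps\in(0,\lambda/8]$ such that
\[
(\eps/\lambda)^\sigma\,\|\varphi_{\lambda,\eps}(\opL)\|_{p\to p}\geq\Lambda.
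\]
\end{prp}

It is essential for us that $N$ does not depend on $M$. Throughout the proof, set
\[
\eta=\frac{\sigma_p-\sigma}{2n+2}\in(0,1/4).
\]
We write $a\lsa b$ if $a\leq\Lambda^Cb$ for some $C=C(n,\eta)$. All the widths $\eps$ that occur are at most $\Lambda^{-N}$. Hence any quantity that is $\lsa\eps^\eta$ is as small as we like, once $N$ is large.

\subsection{Choice of a spectral window}
Let $\Psi(\lambda,\eps)=\|P([\lambda-\eps,\lambda+\eps])\chr_Z\|^2$. We use the limiting absorption principle on asymptotically conic manifolds \cite[Section 1]{RT}: the operators $\chr_Z(\opL-\lambda-i\eps)^{-1}\chr_Z$ are bounded uniformly for $\eps>0$ and $\lambda$ in a compact subset of $(0,\infty)$. Taking imaginary parts gives
\begin{equation}\label{eq:lap}
\Psi(\lambda,\eps)\leq C(M,\lambda_0)\,\eps\qquad\text{for }\lambda\in[\lambda_0/2,2\lambda_0].
\end{equation}
The size of this constant will play no role.

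Let $\eps_j=2^{-j}\eps_0$. Suppose that $\lambda_j$ has been chosen and $\Psi(\lambda_j,\eps_j)>\eps_j^{2\eta}$; for $j=0$ this holds by \eqref{eq:conc}. Split $[\lambda_j-\eps_j,\lambda_j+\eps_j]$ into four equal intervals. Since $\|P(I)\chr_Z\|^2=\|\chr_ZP(I)\chr_Z\|$ is subadditive in $I$, the centre $\lambda_{j+1}$ of one of them satisfies $\Psi(\lambda_{j+1},\eps_{j+1}/2)\geq\eps_{j+1}^{2\eta}/4$. If $\Psi(\lambda_{j+1},\eps_{j+1})\leq\eps_{j+1}^{2\eta}$ we stop, and otherwise we continue.

All the $\lambda_j$ lie within $2\eps_0\leq\lambda_0/2$ of $\lambda_0$. By \eqref{eq:lap}, the process stops. We obtain $\lambda$ and $\eps\leq\eps_0$ with
\[
\Psi(\lambda,\eps/2)\geq\eps^{2\eta}/4,\qquad\Psi(\lambda,\eps)\leq\eps^{2\eta}.
\]
Choose $h$ supported in $Z$, with $\|h\|=1$, such that
\[
u=\varphi_{\lambda,\eps}(\opL)h\qquad\text{satisfies}\qquad\mu:=\|u\|\geq\eps^\eta/3.
\]
Since $u\in\Ran P([\lambda-\eps,\lambda+\eps])$, we have
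\begin{equation}\label{eq:u}
\|\chr_Zu\|\leq\eps^\eta\mu,\qquad\|(\opL-\lambda)u\|\leq\eps\mu,\qquad\|\nabla u\|\lsa\mu.
\end{equation}

\subsection{Escape from bounded regions}
Multiplication by $r^{(n-1)/2}$ identifies $L^2$ of the cone with $L^2((1,\infty);L^2(Y))$. It transforms $\opL$ into
\[
-\partial_r^2+r^{-2}A,\qquad A=-\Delta_Y+(n-1)(n-3)/4\geq0.
\]
Let $w=r^{(n-1)/2}u$, and let $w_k$ be its components in an orthonormal basis of eigenfunctions of $A$, with eigenvalues $a_k$. By \eqref{eq:u},
\begin{equation}\label{eq:ode}
-w_k''+(a_kr^{-2}-\lambda)w_k=\Gamma_k,\qquad\sum_k\|\Gamma_k\|^2\leq\eps^2\mu^2,\qquad\sum_k\|w_k'\|^2\lsa\mu^2.
\end{equation}
The next lemma is based on the classical energy identity for a monotone potential (cf.\ \cite[Section 5.2]{DM}). It is a one-dimensional form of the exterior estimates in \cite{CV,RT}.

\begin{lem}\label{lem:energy}
Let $a\geq0$, and let $y\in H^2((1,\infty))$ solve $-y''+(ar^{-2}-\lambda)y=G$. Set $\beta=2\int_1^\infty|G||y'|$. Then
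\[
e(r):=|y'(r)|^2+(\lambda-ar^{-2})|y(r)|^2\leq\beta\qquad\text{for all }r>1.
\]
If $y$ vanishes near $1$, then $\lambda\int_1^R|y|^2\leq2R\beta$ for all $R>1$.
\end{lem}

\begin{proof}
We have $e'=2ar^{-3}|y|^2-2\Real(G\bar y')$. Both $e$ and $e'$ are integrable, so $e(\infty)=0$, and integrating from $r$ to $\infty$ gives $e\leq\beta$. If $y$ vanishes near $1$, integrating over the whole half-line gives $\int2ar^{-3}|y|^2\leq\beta$. Hence $\lambda\int_1^R|y|^2\leq\int_1^R(e+ar^{-2}|y|^2)\leq R\beta+R\beta/2$.
\end{proof}

Apply the lemma to $\chi w_k$, where $\chi$ is a fixed smooth cutoff equal to $0$ for $r\leq2$ and to $1$ for $r\geq3$. The right-hand side is $\chi\Gamma_k-2\chi'w_k'-\chi''w_k$. Caccioppoli's inequality and \eqref{eq:u} show that
\[
\sum_k\|w_k\|_{H^1((2,3))}^2\lsa\eps^{2\eta}\mu^2.
\]
So the sum over $k$ of the corresponding quantities $\beta$ is $\lsa\eps^{2\eta}\mu^2$. Taking $R=\eps^{-\eta}$ and using \eqref{eq:u} on $Z$, we obtain
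\begin{equation}\label{eq:escape}
\|\chr_{M\setminus\{r\geq\eps^{-\eta}\}}u\|^2\lsa\eps^\eta\mu^2.
\end{equation}

\subsection{High angular momenta}
Let $\nu=\eps^{-\eta/2}$, and let $\Pi=\chr_{(\nu^2,\infty)}(A)$ act on each sphere of the cone. Let $Q=\chi_1(r)\Pi$, where $\chi_1$ is a fixed smooth cutoff equal to $0$ for $r\leq5$ and to $1$ for $r\geq6$. This is a bounded self-adjoint operator on $L^2(M)$, and $Qh=0$. We claim that
\begin{equation}\label{eq:angular}
\|Qu\|\lsa\eps\mu.
\end{equation}

Let $P_0=P([0,4\Lambda])$ and $f\in\Ran P_0$. Set $f_j=\Pi(r^{(n-1)/2}\opL^jf)$, so that $(-\partial_r^2+r^{-2}A)f_j=f_{j+1}$. Take intervals $I'\Subset I\subseteq(4,7)$, and a cutoff $\zeta\in C_c^\infty(I)$ equal to $1$ on $I'$. Testing the equation against $\zeta^2f_j$, and using that $A\geq\nu^2$ on $\Ran\Pi$, we get
\[
\|f_j'\|_{L^2(I')}+\nu\|f_j\|_{L^2(I')}\lesssim\|f_j\|_{L^2(I)}+\|f_{j+1}\|_{L^2(I)}.
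\]
Iterating along a fixed chain of intervals gives, for every integer $k\geq1$,
\[
\|f_0\|_{H^1((5,6))}\lesssim_k\nu^{-k}(4\Lambda)^{k+1}\|f\|.
\]
Now $[\opL,Q]=\Pi[\opL,\chi_1]$ is a first-order operator in $r$ supported in $5\leq r\leq6$. Taking $k\geq6/\eta$, we conclude that $\|[\opL,Q]P_0\|\lsa\eps^3$.

By Duhamel's formula, $\|[Q,e^{it\opL}]P_0\|\leq|t|\,\|[\opL,Q]P_0\|$. Let $m_1=\varphi_{\lambda,\eps}(\opL)$ and $m_2=\varphi_{\lambda,2\eps}(\opL)$. Fourier inversion gives $\|[Q,m_i]P_0\|\lsa\eps^2$ for $i=1,2$. Since $m_1=m_1m_2$ and $Qh=0$,
\[
Qu=[Q,m_1]m_2h+m_1[Q,m_2]h.
\]
Here $m_i=P_0m_i$, and $m_1[Q,m_2]$ is the adjoint of $-[Q,m_2]m_1$. So $\|Qu\|\lsa\eps^2$, which implies \eqref{eq:angular}.

\subsection{Conclusion}
If $a_k\leq\nu^2$ and $r\geq\eps^{-\eta}$, then $a_kr^{-2}\leq\eps^\eta\leq\lambda/2$. The first part of Lemma \ref{lem:energy}, \eqref{eq:ode} and the Cauchy--Schwarz inequality therefore give
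\begin{equation}\label{eq:flux}
\|(1-\Pi)w(r)\|_{L^2(Y)}^2\lsa\eps\mu^2\qquad\text{for }r\geq\eps^{-\eta}.
\end{equation}
Define
\[
v=\chr_{\{r\geq\eps^{-1+\eta}\}}(1-\Pi)u.
\]
Integrating \eqref{eq:flux} over $\eps^{-\eta}\leq r\leq\eps^{-1+\eta}$, and using \eqref{eq:escape} and \eqref{eq:angular}, we find that $\|u-v\|^2\lsa\eps^\eta\mu^2$. So $\|v\|\geq\mu/2$.

The range of $1-\Pi$ in $L^2(Y)$ is a rotation-invariant space of spherical harmonics of degree at most $\nu$. Its dimension is $O(\nu^{n-1})$, so its elements satisfy $\|f\|_\infty^2\lesssim\nu^{n-1}\kappa^{1-n}\|f\|^2$. Thus, by \eqref{eq:flux},
\[
\|v\|_\infty^2\lsa\nu^{n-1}\eps^{(n-1)(1-\eta)}\eps\mu^2\leq\eps^{n-2n\eta}\mu^2.
\]
Let $\vartheta=2/p-1$. Since $v$ is an orthogonal projection of $u$,
\[
\|v\|^2=\langle u,v\rangle\leq\|u\|_p\|v\|_{p'}\leq\|u\|_p\|v\|^{1-\vartheta}\|v\|_\infty^\vartheta.
\]
It follows that $\eps^{-\sigma_p+(n+1)\eta}\lsa\|u\|_p$. On the other hand, $\|h\|_p\leq\Vol(Z)^{1/p-1/2}\leq\Lambda$. By our choice of $\eta$,
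\[
\eps^{-(\sigma_p-\sigma)/2}\lsa(\eps/\lambda)^\sigma\|\varphi_{\lambda,\eps}(\opL)\|_{p\to p}.
\]
For $N$ large, this proves Proposition \ref{prp:cone}.

\section{Tunnelling estimates}\label{s:tunnel}

Let $M$ be complete, with a possibly measurable metric. Let $\cS\subseteq L^2(M)$ be the space of functions that transform according to a fixed unitary character under a group of isometries. Let $\rho$ be a function that is invariant under this group and Lipschitz, with $|\nabla\rho|\leq1$. Let $D>0$, and set
\[
U=\{\rho<D\},\qquad W=\{\rho>0\}.
\]
We assume that $U$ is precompact and that, for some $E_*,b>0$,
\begin{equation}\label{eq:barrier}
\|\nabla f\|^2\geq(E_*+2b^2)\|f\|^2\qquad\text{for all }f\in\cS\cap H_0^1(U\cap W).
\end{equation}
The following statement is an application of Agmon's method \cite{Ag}.

\begin{prp}\label{prp:tunnel}
There is an absolute constant $C_0$ such that the following holds. Suppose that $bD\geq C_0$, and set $K=E_*+b^2$ and $\eps=C_0Ke^{-bD/3}$.
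\begin{enumerate}[label=(\roman*)]
\item\label{en:quasi} Suppose that the Dirichlet Laplacian on $U$ has an eigenfunction in $\cS$ with eigenvalue $E\leq E_*$. Then there is $f\in\cS$, vanishing outside $U$, with
\[
\|f\|\leq1,\qquad\|P((E-\eps,E+\eps))f\|^2>1/2.
\]
\item\label{en:local} Let $u\in\cS$ satisfy $\|u\|=1$ and $\opL u=\lambda u$, with $\lambda\leq E_*$. If $\lambda$ has distance at least $d\in(0,K]$ from the spectrum of the Dirichlet Laplacian on $W$, then $\|\chr_{M\setminus U}u\|\leq\eps/d$.
\end{enumerate}
\end{prp}

\begin{proof}
Let $u$ be the normalised eigenfunction in either part, extended by zero if necessary, and let $\lambda\leq E_*$ be its eigenvalue. For every bounded, real, Lipschitz function $\xi$,
\begin{equation}\label{eq:ims}
\|\nabla(\xi u)\|^2-\lambda\|\xi u\|^2=\|u\nabla\xi\|^2.
\end{equation}
Take $\xi=\exp(b\min\{\rho,D-\rho\}_+)-1$, so that $|\nabla\xi|\leq b(\xi+1)$. By \eqref{eq:barrier} and \eqref{eq:ims}, $\sqrt2\|\xi u\|\leq\|\xi u\|+1$, whence $\|\xi u\|\leq3$. Then \eqref{eq:ims} also gives $\|(\xi+1)\nabla u\|\lesssim\sqrt K$. On the strip $T=\{D/3\leq\rho\leq2D/3\}$ we therefore have
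\begin{equation}\label{eq:strip}
\|\chr_Tu\|+K^{-1/2}\|\chr_T\nabla u\|\lesssim e^{-bD/3}.
\end{equation}

Let $\chi$ be the continuous function of $\rho$ that equals $1$ for $\rho\leq D/3$, equals $0$ for $\rho\geq2D/3$, and is affine in between. Then $|\nabla\chi|\leq b$. In case \ref{en:quasi}, let $f=\chi u$ and $\mathcal H=\opL$. In case \ref{en:local}, let $f=(1-\chi)u$, and let $\mathcal H$ be the Dirichlet Laplacian on $W$. For every $w$ in the form domain of $\mathcal H$, the equation for $u$ and \eqref{eq:strip} give
\[
\begin{split}
|\langle\nabla f,\nabla w\rangle-\lambda\langle f,w\rangle|&=\Bigl|\int\nabla\chi\cdot(u\nabla\bar w-\bar w\nabla u)\Bigr|\\
&\lesssim b\,e^{-bD/3}\bigl(\|\nabla w\|+\sqrt K\|w\|\bigr).
\end{split}
\]
For $d\in(0,K]$, let $f_d=\chr_{[d,\infty)}(|\mathcal H-\lambda|)f$, and take $w=(\mathcal H-\lambda)^{-1}f_d$. The left-hand side is then $\|f_d\|^2$, while $\|w\|\leq\|f_d\|/d$ and $\|\nabla w\|^2\leq2K\|f_d\|^2/d^2$. Hence
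\[
\|f_d\|\lesssim Ke^{-bD/3}/d.
\]
In case \ref{en:local} we have $f_d=f$, and $f=u$ outside $U$, so we are done.

In case \ref{en:quasi}, take $d=\eps$. For $C_0$ large, $\eps\leq K$ and $\|f_\eps\|\leq1/4$. Moreover $(1-\chi)u\in H_0^1(U\cap W)$, so \eqref{eq:barrier}, \eqref{eq:ims} and \eqref{eq:strip} give $\|(1-\chi)u\|\lesssim e^{-bD/3}$. Thus $\|f\|\geq9/10$, and \ref{en:quasi} follows.
\end{proof}

\section{Nonnegative Ricci curvature}\label{s:ricci}

Here we prove Theorem \ref{thm:ricci}.

\subsection{The metric}
Let $\kappa<1$ be close to $1$. Let $f$ be a smooth odd function with $f'(0)=1$, $f''<0$ on $(0,1)$, and $f'=\kappa$ on $[1,\infty)$. The metric
\[
g_0=dr^2+f(r)^2g_{S^{n-1}}
\]
on $\RR^n$ satisfies $\kappa^2g_{\mathrm E}\leq g_0\leq g_{\mathrm E}$. Its sectional curvatures lie between $-f''/f$ and $(1-f'^2)/f^2$, so they are nonnegative, and positive for $0<r<1$. For $r\geq1$ it is a round cone, with radial variable $f(r)/\kappa$.

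Let $\gamma$ be the circle of radius $1/2$ about the origin in the $(x_1,x_2)$-plane, and let $\varrho$ be the $g_0$-distance from $\gamma$. On a small tube $\{\varrho\leq\ell_0\}$, the function $\varrho^2$ is smooth, $\Ric_{g_0}$ is positive definite, and
\[
\nabla^2\varrho=\varrho^{-1}\Theta+O(1),
\]
where $\Theta\geq0$ is the quadratic form of an orthogonal projection of rank $n-2$.

Let $\zeta$ be a smooth cutoff with $0\leq\zeta\leq1$, equal to $1$ on $[0,\ell_0/2]$ and to $0$ on $[3\ell_0/4,\infty)$. For $\alpha\in(0,1)$ and $\ell\in(0,\ell_0/4)$, define
\[
h(\tau)=\alpha\,\zeta(\tau)\,\tau(\tau^2+\ell^2)^{-5/8},\qquad\psi=\int_\varrho^\infty h(\tau)\,d\tau,\qquad g=e^{2\psi}g_0.
\]
Near $\gamma$ we have $\psi=\mathrm{const}-\frac43\alpha(\varrho^2+\ell^2)^{3/8}$, so $g$ is smooth. Also $0\leq\psi\lesssim\alpha$. Hence $A^{-1}g_{\mathrm E}\leq g\leq Ag_{\mathrm E}$ if $1-\kappa$ and $\alpha$ are small.

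With derivatives taken with respect to $g_0$,
\[
\Ric_g=\Ric_{g_0}-(n-2)(\nabla^2\psi-d\psi\otimes d\psi)-\bigl(\Delta\psi+(n-2)|\nabla\psi|^2\bigr)g_0.
\]
Writing $h=h(\varrho)$, we have
\[
-\nabla^2\psi=h'\,d\varrho\otimes d\varrho+\frac h\varrho\,\Theta+O(h),\qquad-\Delta\psi=h'+(n-2)\frac h\varrho+O(h).
\]
For $0<\varrho\leq\ell_0/2$ we have $h'\geq-h/(4\varrho)$ and $h\leq\varrho^{-1/4}$. Therefore
\[
\Ric_g-\Ric_{g_0}\geq h\Bigl(\frac{3n-7}{4\varrho}-C-C\varrho^{-1/4}\Bigr)g_0,
\]
where $C$ depends only on $g_0$. Since $n\geq3$, this is nonnegative if $\ell_0$ is small. Fix such an $\ell_0$. For $\ell_0/2\leq\varrho\leq\ell_0$, the first two derivatives of $\psi$ are $O(\alpha)$, uniformly in $\ell$. So we can fix $\alpha$ such that $\Ric_g\geq0$ everywhere, for every $\ell$.

\subsection{The trap}
Let $\omega$ be the polar angle in the $(x_1,x_2)$-plane. The rotations generated by $\partial_\omega$ preserve $g$ and $\varrho$. On the tube, the function $a=|\partial_\omega|_g=e^\psi|\partial_\omega|_{g_0}$ is smooth and positive, and $|\nabla\omega|_g=1/a$. Let $a_\gamma$ be its value on $\gamma$. On the shell $\ell\leq\varrho\leq2\ell$,
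\[
\log a_\gamma-\log a\geq\tfrac43(2^{3/8}-1)\,\alpha\,\ell^{3/4}-C\ell.
\]
Fix $\ell$ so small that this is positive. Then $a^{-2}\geq a_\gamma^{-2}+4c$ on the shell, for some $c>0$.

For a large integer $k$, let $\cS$ be the space of functions with $\partial_\omega u=iku$. These satisfy $|\nabla u|_g\geq k|u|/a$ on the tube. So the assumptions of Section \ref{s:tunnel} hold with
\[
\rho=\varrho-\ell,\qquad D=\ell,\qquad E_*=k^2(a_\gamma^{-2}+2c),\qquad b=k\sqrt c.
\]
Fix a smooth, real, rotation-invariant $v\neq0$, supported so close to $\gamma$ that $\varrho<\ell$ and $a^{-2}\leq a_\gamma^{-2}+c$ on its support. The Rayleigh quotient of $e^{ik\omega}v$ is at most $k^2(a_\gamma^{-2}+c)+O(1)$. Hence, for $k$ large, the lowest Dirichlet eigenvalue $E$ of $U$ in $\cS$ satisfies $k^2\lesssim E\leq E_*$.

By Proposition \ref{prp:tunnel}\ref{en:quasi}, after a fixed rescaling of $g$, the condition \eqref{eq:conc} holds with $\lambda_0$ comparable to $k^2$ and $\eps_0$ exponentially small in $k$. Let $p\in[1,2)$ and $\sigma\in[0,\sigma_p)$. Proposition \ref{prp:cone}, with $\Lambda=k^3$, yields pairs $(\lambda,\eps)$ with
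\[
\lambda\to\infty,\qquad(\eps/\lambda)^\sigma\|\varphi_{\lambda,\eps}(\opL)\|_{p\to p}\to\infty.
\]
Theorem \ref{thm:ricci} now follows from Proposition \ref{prp:reduction} and duality.

\section{Convex hypersurfaces}\label{s:convex}

\subsection{A potential well}
Write the points of $\RR^{n+1}$ as $(x,t)$, with $x=(y,x')\in\RR\times\RR^{n-1}$. In this section $\cS$ is the space of functions that are odd in $y$. For $B\geq1000$, $0<\theta\leq B^{-4}$ and $\tau\in[0,1]$, define the convex function
\[
G_\tau(x)=\max\Bigl\{\tau B|y|,\ \tau B^3|x'|,\ \frac{|y|+2|x'|-1}{\theta}\Bigr\}.
\]
Set $t_0=B^3$ and $t_1=1/(100\theta)\geq10t_0$. For $t\geq t_0$ the first two entries are inactive, and the level set $\{G_\tau=t\}$ is the double cone
\begin{equation}\label{eq:bicone}
|y|+2|x'|=1+\theta t.
\end{equation}
Let $U_\tau$ be the part of the graph of $G_\tau$ where $t<t_1$. It lies over the fixed domain $\{|y|+2|x'|<1.01\}$, and $|\nabla G_\tau|\leq4/\theta$. Let $E(\tau)$ be the lowest odd Dirichlet eigenvalue of $U_\tau$.

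\begin{lem}\label{lem:well}
There is $B_0=B_0(n)$ such that, for $B\geq B_0$, the following hold.
\begin{enumerate}[label=(\roman*)]
\item\label{en:bar} Every odd $f\in H_0^1(U_\tau\cap\{t>t_0\})$ satisfies $\|\nabla f\|^2\geq\frac92\|f\|^2$. Moreover $E(0)\geq9/2$.
\item\label{en:low} $\theta^2\lesssim E(1)\leq7/2$.
\end{enumerate}
\end{lem}

\begin{proof}
By density we may work with Lipschitz functions. Each half $\{\pm y>0\}$ of the surface \eqref{eq:bicone} is a cone of dimension $n-1$, with slant height $l=\sqrt5(1+\theta t)/2$. An odd function vanishes on its base. The first Dirichlet eigenvalue of this cone is $j^2/l^2$, where $j$ is the first positive zero of the Bessel function $J_{(n-3)/2}$. Since $n\geq3$, we have $j>2.4$. So for $t\leq t_1$,
\[
\frac{j^2}{l^2}\geq\frac{4\,(2.4)^2}{5\,(1.01)^2}>\frac92.
\]
On the part of the graph foliated by these double cones, $|\nabla t|$ is constant almost everywhere. Integrating over $t$ with the coarea formula proves \ref{en:bar}; note that all of $U_0$ is foliated in this way.

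For the lower bound in \ref{en:low}, compare with the Euclidean Poincar\'e inequality in $\{|x|<2\}$. The energy on the graph is at least $c\theta$ times the Euclidean energy, and the area element is at most $C\theta^{-1}dx$.

For the upper bound, take $f=\xi(t)\,y$, where $\xi(t)=\xi_0(t/B^2)$ and $\xi_0\in C_c^\infty((1,2))$ is fixed and nonzero. For $B^2\leq t\leq2B^2$, let $\varrho(t)=t/B^3\in[1/B,2/B]$. The level set $\{G_1=t\}$ consists of the tube
\[
|x'|=\varrho(t),\qquad|y|\leq1+\theta t-2\varrho(t)=1+O(1/B),
\]
together with two conical caps, of area $O(\varrho(t)^{n-1})$. On the graph, $|\nabla t|=1+O(1/B)$ along the tubes, and $1/2\leq|\nabla t|\leq1$ along the caps. Also $|\nabla y|\leq1$ and $|y|\leq2$. The coarea formula gives
\[
\frac{\|\nabla f\|^2}{\|f\|^2}\leq\frac{(2+O(1/B))\int(|\xi|+2|\xi'|)^2\varrho^{n-2}\,dt}{(2/3+O(1/B))\int\xi^2\varrho^{n-2}\,dt}=3+O(1/B),
\]
uniformly in $\theta$. This is at most $7/2$ for $B$ large.
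\end{proof}

Consequently, on any complete hypersurface that is symmetric in $y$ and whose part below height $t_1$ is $U_\tau$, the assumptions of Section \ref{s:tunnel} hold with
\begin{equation}\label{eq:param}
\rho=t-t_0,\qquad D=t_1-t_0\geq\frac1{200\,\theta},\qquad E_*=4,\qquad b=\frac12.
\end{equation}
The width $\eps$ in Proposition \ref{prp:tunnel} is then $O(e^{-c/\theta})$, with $c>0$ absolute.

\subsection{Approximation}
The graph of a convex function $F$ on $\RR^n$ is identified with $\RR^n$, endowed with the complete metric $g_{\mathrm E}+dF\otimes dF$. If convex functions converge locally uniformly, their gradients are locally uniformly bounded and converge almost everywhere. So the following standard facts apply to their graphs.

\begin{lem}\label{lem:approx}
Let $g_j$ and $g$ be measurable metrics, locally uniformly bounded above and below, with $g_j\to g$ almost everywhere.
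\begin{enumerate}[label=(\roman*)]
\item\label{en:lsc} Suppose that they are complete metrics on $\RR^n$. Then the quantities $\|m(\opL)\|_{p\to p}$ and $\|P(J)\chr_U\|$ are lower semicontinuous along the sequence, for every $m\in C_c(\RR)$, $p\in[1,\infty]$, open interval $J$ and bounded open set $U$.
\item\label{en:cpt} Suppose that they are defined on a closed manifold, or on the closure of a bounded domain with Dirichlet conditions, and are invariant under a fixed reflection. Then the odd eigenvalues converge. Normalised odd eigenfunctions with bounded eigenvalues converge in $L^2$, along subsequences, to eigenfunctions of the limit.
\end{enumerate}
\end{lem}

\begin{proof}
Let $w_j$ and $w$ be the volume densities in \ref{en:lsc}. Let $f$ be bounded and compactly supported. The functions $u_j=(\opL_j\pm i)^{-1}(w_j^{-1/2}f)$ have bounded $L^2$ norms and energies with respect to $g_j$. Along a subsequence they converge, weakly in $H^1_{\mathrm{loc}}$ and strongly in $L^2_{\mathrm{loc}}$, to a function $u$ of finite norm and energy solving $(\opL\pm i)u=w^{-1/2}f$ weakly. By completeness, $u$ belongs to the form domain, so $u=(\opL\pm i)^{-1}(w^{-1/2}f)$.

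Thus the operators $w_j^{1/2}\opL_jw_j^{-1/2}$ on $L^2(\RR^n)$ converge in the weak resolvent sense, and hence in the strong resolvent sense. It follows that $\langle m(\opL_j)f,h\rangle_{g_j}\to\langle m(\opL)f,h\rangle_g$ for all bounded, compactly supported $f$ and $h$. The $L^p$ norms of $f$ and $h$ converge too. Taking suprema gives \ref{en:lsc}, because $\|P(J)\chr_U\|$ is the supremum of $\|m(\opL)\chr_U\|$ over $m\in C_c(J)$ with $0\leq m\leq1$.

In \ref{en:cpt}, the min-max principle with fixed test spaces shows that the eigenvalues are upper semicontinuous. By Rellich's theorem, orthonormal eigenfunctions with bounded eigenvalues converge along subsequences, strongly in $L^2$ and weakly in $H^1$, to orthonormal eigenfunctions of the limit. This gives lower semicontinuity.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Write $\cN_{p,\sigma}(F)$ for the value of $\cN_{p,\sigma}$ on the graph of $F$. Fix $p\in[1,2)$, $\sigma\in[0,\sigma_p)$ and $k>0$. By Lemma \ref{lem:approx}\ref{en:lsc}, the set
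\begin{equation}\label{eq:open}
\{F\in X_n:\cN_{p,\sigma}(F)>k\}
\end{equation}
is open. We show that it is dense.

Let $F_0\in X_n$ and $R>0$. Let $F_*$ be the supremum of the affine functions tangent to $F_0$ at the points of $\{|x|\leq R+1\}$. It is convex, agrees with $F_0$ on this ball, and is Lipschitz, with constant $A$ say. Fix $B\geq\max\{B_0,2A\}$, so that $G_1(x)\geq A|x|$. For $\theta$ small, to be chosen below, set
\[
\Gamma(x)=(4|x|-5)/\theta,\qquad G=\max\{G_1,\Gamma\}.
\]
Then $G=G_1$ on $\{G_1\leq t_1\}$, since $\Gamma<0$ there. Also $G_1(x)\leq\sqrt5|x|/\theta$, so
\begin{equation}\label{eq:dominate}
\Gamma-G_1\geq\frac1{4\theta}\qquad\text{for }|x|\geq3.
\end{equation}
By Lemma \ref{lem:well}, \eqref{eq:param} and Proposition \ref{prp:tunnel}\ref{en:quasi}, on the graph of $G$ we have
\begin{equation}\label{eq:model}
\|P((E-\eps,E+\eps))\chr_{\{|x|<2\}}\|^2>1/2,\qquad\theta^2\lesssim E\leq7/2,\qquad\eps\lesssim e^{-c/\theta}.
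\end{equation}

We now attach a large copy of this graph to that of $F_0$. Choose $c_0$ such that $4|x|/\theta-c_0<F_0(x)-1$ for $|x|\leq R+1$. For $T$ large, let $\Phi_T$ be the convolution of
\[
\max\{F_*,\ TG_1(\cdot/T)-c_0\}
\]
with a smooth radial probability density supported in $\{|x|<1/T\}$. Let $F_T$ be a regularised maximum of $\Phi_T$ and $T\Gamma(\cdot/T)-c_0$. Here a regularised maximum is the convolution of $\max$ on $\RR^2$ with a smooth radial probability density of small support. It is convex and nondecreasing in each argument, and equals $\max$ when the arguments differ by at least $1$. For $T$ large, the function $F_T$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item On $\{|x|\leq R\}$ it is the mollification of $F_0$, so it converges to $F_0$ there with all derivatives. In particular $F_T$ is smooth near $0$, and $F_T\in X_n$.
\item The rescaled function $\widetilde F_T=T^{-1}F_T(T\,\cdot)$ is $(4/\theta)$-Lipschitz. It converges locally uniformly to $G$, because $\lim_TT^{-1}F_*(Tx)\leq A|x|\leq G_1(x)$.
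\item $\widetilde F_T=\Gamma-c_0/T$ for $|x|\geq3$. This follows from \eqref{eq:dominate} and $A\leq1/\theta$.
\end{enumerate}
By (b) and Lemma \ref{lem:approx}\ref{en:lsc}, the inequality \eqref{eq:model} holds on the graph of $\widetilde F_T$ for all large $T$.

By (c), over $\{|x|>3\}$ this graph is a round cone, with $\kappa=(1+16/\theta^2)^{-1/2}$ and radial variable $|x|/\kappa$. Multiply all lengths by $\kappa/3$. We are then in the setting of Section \ref{s:cone}, with $Z=\{|x|<12\}$ and $\Vol(Z)\lesssim1$. The condition \eqref{eq:conc} holds with
\[
1\lesssim\lambda_0\lesssim\theta^{-2},\qquad\eps_0\lesssim\theta^{-2}e^{-c/\theta}.
\]
None of these bounds depends on $T$. Choose $\theta$ so small that Proposition \ref{prp:cone} applies with $\Lambda=\theta^{-3}>k$. Then, by scale invariance,
\[
\cN_{p,\sigma}(F_T)=\cN_{p,\sigma}(\widetilde F_T)>k
\]
for all large $T$. Since $R$ is arbitrary, (a) shows that the set \eqref{eq:open} is dense.

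The set of $F\in X_n$ whose Hessian is positive definite on a given closed ball is also open and dense, as one sees by adding a small multiple of $|x|^2$. By Baire's theorem, for $F$ in a residual set, the Hessian is positive definite everywhere and $\cN_{p,\sigma}(F)=\infty$ for all rational $p\in[1,2)$ and rational $\sigma\in[0,\sigma_p)$.

The restriction to rational exponents can be dropped. Indeed, if $\cN_{p,\sigma}(F)<\infty$, then interpolation with $L^2$ gives $\cN_{\tilde p,\tilde\sigma}(F)<\infty$ for all $\tilde p\in(p,2)$ and $\tilde\sigma\geq\sigma\,\sigma_{\tilde p}/\sigma_p$.

The graph of such an $F$ has positive sectional curvature, by the Gauss equation. Along any unit-speed geodesic the height $t$ has positive second derivative, bounded away from zero on compact sets, so no geodesic is trapped. Proposition \ref{prp:reduction}\ref{en:red} completes the proof.

\subsection{Proof of Theorem \ref{thm:eigen}}
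Fix $B=B_0$, and an integer $N\geq2$ with $n-n/N>\beta$. For $\theta$ small, let $H=\theta^{-N}$, and let $\Sigma_\tau$ be the boundary of the convex body
\[
\{(x,t):G_\tau(x)\leq t\leq H\}.
\]
By \eqref{eq:bicone} and the bound on $\nabla G_\tau$,
\begin{equation}\label{eq:size}
\diam\Sigma_\tau\lesssim H,\qquad\Vol(\Sigma_\tau)\gtrsim\theta^{n-1}H^n,\qquad\Vol(U_\tau)\lesssim\theta^{-1}.
\end{equation}

The set $W=\Sigma_\tau\cap\{t>t_0\}$ does not depend on $\tau$. The body contains a unit ball, and radial projection from its centre maps $\Sigma_\tau$ to the unit sphere with bi-Lipschitz constant at most $H^C$. By the min-max principle, the Dirichlet Laplacian on $W$ has at most $H^{C'}$ eigenvalues below $5$. So there is $E\in[3.5,3.9]$ at distance at least $H^{-C''}$ from its spectrum. The exponents here depend only on $n$.

The function $\tau\mapsto E(\tau)$ is continuous by Lemma \ref{lem:approx}\ref{en:cpt}. By Lemma \ref{lem:well}, we can choose $\tau$ with $E(\tau)=E$. Apply Proposition \ref{prp:tunnel} on $\Sigma_\tau$, with the parameters \eqref{eq:param}. Part \ref{en:quasi} shows that $\Sigma_\tau$ has an odd eigenvalue $\lambda$ with $|\lambda-E|\lesssim e^{-c/\theta}$. For $\theta$ small, $\lambda\leq4$, and $\lambda$ is at distance at least $H^{-C''}/2$ from the Dirichlet spectrum of $W$. By part \ref{en:local}, every normalised odd eigenfunction $u$ with eigenvalue $\lambda$ satisfies
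\[
\|\chr_{U_\tau}u\|^2\geq3/4.
\]

Approximate the body by smooth convex bodies with positive principal curvatures, symmetric in $y$. These are obtained by regularising the support function in an orthogonally invariant way and adding a small ball \cite[Section 3.4]{Sch}. Pull the metrics of their boundaries back to the unit sphere by radial projection from an interior point on the $t$-axis. The resulting metrics are uniformly bounded above and below, and converge almost everywhere.

By Lemma \ref{lem:approx}\ref{en:cpt}, one of these boundaries $\Sigma$ satisfies the first two bounds in \eqref{eq:size}, and has a normalised eigenfunction $u$, with eigenvalue in $[3,5]$, that carries at least half of its $L^2$ mass on a set of volume $O(\theta^{-1})$. Hence
\[
\Vol(\Sigma)\,\|u\|_\infty^2\gtrsim\theta^nH^n=H^{n-n/N},
\]
whereas the right-hand side of \eqref{eq:sup} is $O(H^\beta)$. Letting $\theta\to0$ proves the theorem.

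\end{document}
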